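\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Du}{\mathcal{D}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\nm}[1]{\lVert#1\rVert}

\title{Bounds for arithmetic progressions without nilsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that, for each $k\ge3$, a subset of $\{1,\ldots,N\}$ with no $k$-term arithmetic progression has size
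\[\ll N\exp\big(-c_k\sqrt{\log\log N}\big).\]
The case $k=5$ contains the theorem of Leng, Sah, and Sawhney on five-term progressions, with any exponent below $1/2$. We use no nilsequences and quote no inverse theorem for the Gowers norms. The only outside inputs are the Balog--Szemer\'edi--Gowers theorem, the inequalities of Pl\"unnecke--Ruzsa and Weyl, and the usual Cauchy--Schwarz estimates for the Gowers norms.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Write $r_k(N)$ for the maximum size of a subset of $[N]=\{1,\ldots,N\}$ containing no nonconstant arithmetic progression with $k$ terms. Roth \cite{Rot53} showed that $r_3(N)\ll N/\log\log N$. Heath-Brown \cite{Hea87} and Szemer\'edi \cite{Sze90} saved a power of $\log N$ by treating many Fourier coefficients at once, and Kelley and Meka \cite{KM23} obtained a saving of the form $\exp((\log N)^c)$.

For general $k$, the estimate $r_k(N)=o(N)$ is Szemer\'edi's theorem \cite{Sze75}, and Gowers \cite{Gow01} proved it with a saving of a power of $\log\log N$. For $k=4$, Green and Tao saved first $\exp(c\sqrt{\log\log N})$ \cite{GT09} and later a power of $\log N$ \cite{GT17}. Leng, Sah, and Sawhney \cite{LSS23} proved that
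\begin{equation}\label{eq:LSS}
r_5(N)\ll N\exp(-(\log\log N)^c)
\end{equation}
for some $c\in(0,1)$, and then extended this to every $k$ \cite{LSS24a}. A recent preprint of OpenAI \cite{OAI26} gives the far stronger saving $\exp(c_k(\log N)^{\varepsilon_k})$, by a much longer argument.

These three proofs of \eqref{eq:LSS} are the only ones we know of. Each starts from a quasipolynomial inverse theorem for the Gowers norms \cite{Len23,LSS24b}, itself a difficult result, and continues with a quantitative analysis of the nilsequences which that theorem supplies. There are short proofs of Szemer\'edi's theorem by regularity methods, such as \cite{Lim26}, but they do not give comparable bounds. Our purpose is to prove \eqref{eq:LSS} directly from textbook tools. Treating every $k$ takes no additional work.

\begin{theorem}\label{thm:main}
For every $k\ge3$ there is $c_k>0$ such that, for all $N\ge3$,
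\[r_k(N)\le 2N\exp\big(-c_k\sqrt{\log\log N}\big).\]
\end{theorem}

\begin{remark}
Taking $k=5$ gives \eqref{eq:LSS} for every $c<1/2$.
\end{remark}

The theorem follows from a statement about approximation in the Gowers norms, which we need only for real-valued functions.

\begin{definition}\label{def:gowers}
Put $\Delta_tu(x)=u(x)u(x+t)$, and $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_s}$ for a tuple $h=(h_1,\ldots,h_s)$. Let $s\ge1$. For a function on $G=\Z/p\Z$, or a finitely supported function on $\Z$, set respectively
\[\nm{u}_{U^s(G)}^{2^s}=\E_{x\in G,\,h\in G^s}\Delta_hu(x),\qquad
\nm{u}_{U^s(\Z)}^{2^s}=\sum_{x\in\Z,\,h\in\Z^s}\Delta_hu(x).\]
For an arithmetic progression $P\subseteq\Z$, set $\nm{u}_{U^s(P)}^{2^s}=|P|^{-s-1}\nm{u1_P}_{U^s(\Z)}^{2^s}$. This is unchanged when $P$ is identified affinely with $[|P|]$. We abbreviate $U^s([N])$ to $U^s[N]$.
\end{definition}

The statement is that an upper bound for averages over long progressions can be made pointwise, at the price of an error with small Gowers norm. We call the approximant $g$ below a \emph{dense model} of $f$.

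\begin{proposition}\label{prop:model}
For every $s\ge1$ there is a constant $C_s$ with the following property. Let $K,L\ge2$ be integers, let $N\ge L^{K^{C_s}}$, and let $\alpha\in[0,1]$. Suppose that $f\colon[N]\to[0,1]$ has mean at most $\alpha$ on every progression in $[N]$ with at least $L$ terms. Then there is $g\colon[N]\to[0,\alpha]$ such that
\[\nm{f-g}_{U^s[N]}\le1/K.\]
\end{proposition}

\subsection{Proof outline}\label{sec:outline}

Suppose that a set of density $\delta$ has density at most $(1+c)\delta$ on every long progression. Its dense model is then close to the constant $\delta$, so the set contains many $k$-term progressions. Hence a set with no $k$-term progression has a constant-factor density increment on a progression of length $N^{(\delta/2)^{O(1)}}$. This can happen only $O(\log(2/\delta))$ times, which gives Theorem~\ref{thm:main}. The use of such large increments comes from \cite{Hea87,Sze90}, and we follow \cite{GT09,LSS23} in obtaining them with the help of Schmidt's recurrence theorem \cite{Sch77}.

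We prove Proposition~\ref{prop:model} by induction on $s$. Take $g\colon[N]\to[0,\alpha]$ to minimize $\nm{f-g}_{U^{s+1}}$. By minimality, $f-g'$ correlates with the dual function of $u=f-g$ for \emph{every} competitor $g'$. We will find a partition of $[N]$ into long progressions such that correlation with this one dual function is controlled by the $U^s$-norms on the parts. The inductive hypothesis provides a competitor for which all these norms are small. No energy increment is needed. Convexity was used to construct dense models by Gowers \cite{Gow10} and by Reingold, Trevisan, Tulsiani, and Vadhan \cite{RTTV08}. Lowering the degree of a dual function, by a different mechanism, is central to work of Peluse and Prendiville \cite{PP19}.

To find the partition we approximate the dual function by random sampling, as in \cite{Tao06,CS10}. The task then becomes to divide the space of shifts $h$ into boxes, so that the common difference $q$ of each box makes $q\xi/p$ nearly an integer for all large Fourier frequencies $\xi$ of $\Delta_hu$. Schmidt's theorem achieves this once the frequencies are known to be locally polynomial in $h$.

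The closest earlier work at this point is that of Gowers \cite{Gow01}, who proved local multilinearity of such frequencies. We take several ideas from him: finding additive structure in the graph of the frequencies, separating its fibres by a random character, linearizing it by Bogolyubov's method \cite{Bog39}, controlling the resulting Bohr sets inductively, and interpolating between sampled slices. The main difficulty in this scheme is that the Bohr set which linearizes one coordinate of $h$ depends on the other coordinates. What makes our proof short is Lemma~\ref{lem:lines}, which names this Bohr set explicitly: \emph{the frequencies of $\Delta_tu$ are linearized in $t$ by the frequencies of $\Delta_{jr}u$, for a random $r$ and small $j$}. Since $r$ can be fixed in advance, these are objects of the same kind with one variable fewer, and the induction closes. The lemma rests on the well-known identity \eqref{eq:symmetry}, which expresses $\Delta_r\Delta_t=\Delta_t\Delta_r$ in Fourier space (compare \cite{Sam07}).

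\subsection*{Notation}

The letters $K$ and $L$, with or without subscripts, denote integers which are at least $2$. Constants named $C$ are positive integers. Implied constants may depend on the fixed parameters $k,s,d,D$ and on nothing else. As $K,L\ge2$, we may absorb constants into $K^{O(1)}$, and any bound of the form $(K^{O(1)}L^{K^{O(1)}})^{K^{O(1)}}$ is again of the form $L^{K^{O(1)}}$.

Throughout, $p$ is prime and $G=\Z/p\Z$. Functions on $G$ are also regarded as periodic functions on $\Z$, and functions on $[N]$ are extended by zero to $\Z$ or to $G$. We write $\nm{\theta}$ for the distance from $\theta\in\R$ to $\Z$, and put $e(\theta)=e^{2\pi i\theta}$, $e_p(x)=e(x/p)$, and $\widehat u(\xi)=\E_{x\in G}u(x)e_p(-\xi x)$. Inner products and $L^2$-norms on $G$ use the uniform probability measure.

If $p>2N$, then a congruence $a+b\equiv a'+b'\pmod p$ between elements of $[N]$ is an equality. So $[N]$ contains the same cubes and progressions in $G$ as in $\Z$, and for $u\colon[N]\to\R$ we have
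\begin{equation}\label{eq:compare}
\nm{u}_{U^s[N]}^{2^s}=(p/N)^{s+1}\nm{u}_{U^s(G)}^{2^s}.
\end{equation}

\subsection{Organization of paper}

Proposition~\ref{prop:model} is proved in Section~\ref{sec:model} and Theorem~\ref{thm:main} in Section~\ref{sec:increment}. Appendix~\ref{app:standard} states the four standard facts that we quote. Appendix~\ref{app:schmidt} proves the form of Schmidt's theorem that we need, and Appendix~\ref{app:deferred} proves two lemmas about polynomials on boxes.

\section{Constructing dense models from dual functions}\label{sec:model}

Fix $s\ge1$. The \emph{dual function} of $u\colon G\to[-1,1]$ for the $U^{s+1}$-norm is
\[\Du u(x)=\E_{h\in G^{s+1}}\prod_{0\ne\omega\in\{0,1\}^{s+1}}u(x+\omega\cdot h),\]
so that $\langle u,\Du u\rangle=\nm{u}_{U^{s+1}(G)}^{2^{s+1}}$. Our main technical result says that on suitable progressions it behaves like a dual function for the $U^s$-norm.

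\begin{proposition}\label{prop:lower}
For every $s\ge1$ there is $C$ with the following property. Let $N\ge L^{K^C}$, let $2N<p\le4N$, and let $u\colon G\to[-1,1]$. Then there is a partition $\mathcal P$ of $[N]$ into progressions with at least $L$ terms such that every $v\colon[N]\to[-1,1]$ satisfies
\[|\langle v,\Du u\rangle|\ll\frac1K+\max_{P\in\mathcal P}\nm{v}_{U^s(P)}.\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:model} given Proposition~\ref{prop:lower}]
For $s=1$, let $g$ be the mean of $f$. We now pass from $s$ to $s+1$. Choose a prime $2N<p\le4N$. By compactness there is $g\colon[N]\to[0,\alpha]$ minimizing $\nm{f-g}_{U^{s+1}(G)}$. Put $u=f-g$.

Let $g'\colon[N]\to[0,\alpha]$ be arbitrary and put $v=f-g'$. The set of admissible $g$ is convex, so the polynomial $t\mapsto\nm{u+t(v-u)}_{U^{s+1}(G)}^{2^{s+1}}$ is minimized over $[0,1]$ at $t=0$. By the symmetry of the cube, its derivative there is $2^{s+1}\langle v-u,\Du u\rangle$. Therefore
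\begin{equation}\label{eq:minimal}
\nm{u}_{U^{s+1}(G)}^{2^{s+1}}\le\langle v,\Du u\rangle.
\end{equation}

Let $K_1=K^{C'}$, with $C'$ large in terms of $s$, and let $L_1=L^{K_1^{C_s}}$. If $C_{s+1}$ is large enough, we may apply Proposition~\ref{prop:lower} to $u$ with parameters $K_1,L_1$. On each part $P$, the inductive hypothesis gives $g'\colon P\to[0,\alpha]$ with $\nm{f-g'}_{U^s(P)}\le1/K_1$. Together these define $g'$ on $[N]$, and for this choice $\langle v,\Du u\rangle\ll1/K_1$. By \eqref{eq:compare} and \eqref{eq:minimal} we get $\nm{u}_{U^{s+1}[N]}^{2^{s+1}}\ll1/K_1$, and so $\nm{u}_{U^{s+1}[N]}\le1/K$.
\end{proof}

\subsection{Lowering the degree on progressions}

We will partition the space of shifts into sets of the following shape.

\begin{definition}\label{def:box}
A \emph{box} of \emph{step} $q\ge1$ is a set $P_1\times\cdots\times P_d\subseteq\Z^d$ whose \emph{sides} $P_i$ are progressions with common difference $q$. Its \emph{width} is $\min_i|P_i|$. Given a partition into boxes, $q(h)$ denotes the step of the box containing $h$. A \emph{row} of a product set in direction $i$ is obtained by fixing all coordinates except the $i$th.
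\end{definition}

A box of step $q$ and width at least $nL$ can be partitioned into boxes of step $nq$ whose sides have between $L$ and $2L$ terms. To do this, split each side into residue classes modulo $nq$, and split each class into consecutive blocks. We call this operation \emph{cutting}; unless a new step is specified we take $n=1$.

\begin{definition}\label{def:spectrum}
For $u\colon G\to[-1,1]$ let $\Spec_K(u)=\{\xi\in G\colon|\widehat u(\xi)|^2\ge1/K\}$. By Parseval's identity this set has at most $K$ elements. A \emph{$K$-spectrum of order $s$} on $G^d$ is a set-valued map
\begin{equation}\label{eq:spectrum}
S(h)=\Spec_K\big(\Delta_{(h_i+y_i)_{i\in I}}u\big),
\end{equation}
where $I\subseteq[d]$ has size $s$, $y\in G^I$, and $u\colon G\to[-1,1]$.
\end{definition}

\begin{proposition}\label{prop:annihilate}
For every $d\ge1$ and $0\le s\le d$ there is $C$ with the following property. Let $p\ge L^{K^C}$, and let $\mathcal S$ be a family of at most $K$ $K$-spectra of order $s$ on $G^d$. Then $[p]^d$ has a partition into boxes of width at least $L$ such that all but at most $p^d/K$ points $h$ satisfy
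\begin{equation}\label{eq:annihilate}
\nm{q(h)\xi/p}\le1/L\qquad\text{for all }S\in\mathcal S\text{ and }\xi\in S(h).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:lower} given Proposition~\ref{prop:annihilate}]
\textbf{Step 1: Sampling the dual function.}
For $h\in G^s$ write $h'=(h_1,\ldots,h_{s-1})$. (The unused last coordinate lets us include the case $s=1$.) Define
\[b_h(x)=\prod_{0\ne\omega\in\{0,1\}^{s-1}}u(x+\omega\cdot h')\]
and, with $U=\Delta_{h'}u$,
\begin{equation}\label{eq:w}
w_h(x)=\E_{t,t'\in G}U(x+t)U(x+t')U(x+t+t')=\sum_{\xi\in G}|\widehat U(\xi)|^2\,\widehat U(\xi)e_p(\xi x).
\end{equation}
Both functions take values in $[-1,1]$, and $\Du u=\E_{h\in G^s}b_hw_h$.

Choose $y_1,\ldots,y_{K^2}\in G^s$ independently and uniformly, and put
\[\varepsilon(h)=\big\lVert\Du u-\E_{j\in[K^2]}b_{h+y_j}w_{h+y_j}\big\rVert_{L^2}.\]
For each fixed $h$ the points $h+y_j$ are independent and uniform, so $\varepsilon(h)^2$ has expectation at most $K^{-2}$. We may therefore fix the $y_j$ so that $\E_h\varepsilon(h)\le1/K$.

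\smallskip\noindent\textbf{Step 2: Choosing the common difference.}
Apply Proposition~\ref{prop:annihilate}, with $d=s$ and parameters $K^2$ and $8KL$, to the spectra $h\mapsto\Spec_{K^2}(\Delta_{h'+y_j'}u)$, which have order $s-1$. Call $h$ \emph{bad} if \eqref{eq:annihilate} fails in this application. Every step $q$ that occurs has $q(8KL-1)\le p\le4N$, and hence $qL\le N$. Cut the boxes so that their sides have between $L$ and $2L$ terms. By averaging, one of the resulting boxes $Q$ satisfies
\[\E_{h\in Q}\big(\varepsilon(h)+1_{h\text{ is bad}}\big)\le2/K.\]
Let $q$ be its step. Obtain $\mathcal P$ by cutting $[N]$ into progressions of step $q$ with between $L$ and $2L$ terms.

Suppose that $h\in Q$ is not bad, that $U=\Delta_{h'+y_j'}u$, and that $x,\tilde x$ lie in the same part $P$. For every $\xi$, either $|\widehat U(\xi)|<1/K$ or $\nm{\xi(x-\tilde x)/p}\le1/(4K)$. In both cases $|\widehat U(\xi)|\,|e_p(\xi x)-e_p(\xi\tilde x)|\le2/K$. By \eqref{eq:w} and Parseval's identity, $w_{h+y_j}$ varies by at most $2/K$ on $P$. Consequently every $v\colon[N]\to[-1,1]$ satisfies
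\begin{equation}\label{eq:local}
|\langle v,\Du u\rangle|\le\frac4K+\sum_{P\in\mathcal P}\frac{|P|}p\,\E_j\E_{h\in Q}\big|\E_{x\in P}v(x)b_{h+y_j}(x)\big|.
\end{equation}

\smallskip\noindent\textbf{Step 3: Cauchy--Schwarz.}
Fix $P$ and $j$. For $x\in P$ and $h\in Q$ write $x=x^0+qn$ and $h'+y_j'=h^0+qm$, where $n$ and the coordinates of $m$ are integers in $[0,2L)$. Define functions on $\Z$ by
\[v_0(n)=(v1_P)(x^0+qn),\qquad
v_\omega(n)=u(x^0+\omega\cdot h^0+qn)1_{0\le n\le2sL}\quad(0\ne\omega\in\{0,1\}^{s-1}).\]
Then
\begin{align*}
\E_{h\in Q}\big|\E_{x\in P}v(x)b_{h+y_j}(x)\big|^2
&\le L^{-s-1}\sum_{m\in\Z^{s-1}}\bigg(\sum_{n\in\Z}\prod_{\omega\in\{0,1\}^{s-1}}v_\omega(n+\omega\cdot m)\bigg)^2\\
&\le L^{-s-1}\prod_{\omega\in\{0,1\}^{s-1}}\nm{v_\omega}_{U^s(\Z)}^2\ll\nm{v}_{U^s(P)}^2.
\end{align*}
The second inequality follows by expanding the square and using Fact~\ref{fact:gowers}(a). The third uses $|P|\le2L$ and the trivial bound $\nm{v_\omega}_{U^s(\Z)}^{2^s}\ll L^{s+1}$. Inserting this in \eqref{eq:local} proves the proposition.
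\end{proof}

\subsection{Annihilating spectra on boxes}

The proof of Proposition~\ref{prop:annihilate} uses three lemmas. By a \emph{line} we mean the graph in $G^2$ of an affine map $G\to G$. The first lemma is proved in Section~\ref{sub:lines}.

\begin{lemma}\label{lem:lines}
There is an absolute constant $C_0$ with the following property. Let $M=K^{C_0}$, let $p>M$, and let $u\colon G\to[-1,1]$. There are sets $E,E'\subseteq G$, each of size at most $p/K$, for which the following is true. Suppose that $r\in G\setminus E'$, that $P=\{t_0+mq\colon0\le m<\ell\}\subseteq G$ with $q\ne0$ and $\ell\ge1$, and that
\begin{equation}\label{eq:bohr}
\nm{q\zeta/p}\le\frac1{M\ell}\qquad\text{for all }\zeta\in\bigcup_{|j|<M}\Spec_M(\Delta_{jr}u).
\end{equation}
Then $\{(t,\xi)\colon t\in P\setminus E,\ \xi\in\Spec_K(\Delta_tu)\}$ is covered by $M$ lines.
\end{lemma}

The other two lemmas concern only polynomials, and are proved in Appendix~\ref{app:deferred}.

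\begin{lemma}\label{lem:interpolate}
Let $Q=P_1\times\cdots\times P_d\subseteq G^d$ be nonempty, and let $T(h)\subseteq G$ for $h\in Q$. Suppose that for every $i$ and every row of $Q$ in direction $i$, the pairs $(h_i,\xi)$ with $h$ in that row and $\xi\in T(h)$ are covered by $K$ lines. Then there is a set $\mathcal F$ of at most $K^{O(1)}$ polynomials $G^d\to G$ of degree at most $d$ such that $T(h)\subseteq\{\phi(h)\colon\phi\in\mathcal F\}$ for all but at most $|Q|/K$ points $h\in Q$.
\end{lemma}

\begin{lemma}\label{lem:partition}
For every $d\ge1$ and $D\ge0$ there is $C$ with the following property. Let $\phi_1,\ldots,\phi_K$ be real polynomials in $d$ variables of degree less than $D$. Every box in $\Z^d$ of width at least $L^{K^C}$ has a partition into boxes of width at least $L$ such that $\nm{q(h)\phi_i(h)}\le1/L$ for all $h$ in the box and all $i$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:annihilate}]
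We fix $d$ and induct on $s$. When $s=0$ the spectra do not depend on $h$, and we apply Lemma~\ref{lem:partition} to the at most $K^2$ constants $\xi/p$. Now let $s\ge1$, and set
\[K_1=4dK^2,\qquad M=K_1^{C_0},\qquad K_2=2dKM,\qquad L_1=L^{K^{C'}},\]
where $C'$ is large in terms of $d$.

\smallskip\noindent\textbf{Step 1: Passing to spectra of lower order.}
Take $S\in\mathcal S$, written as in \eqref{eq:spectrum}, and take $i\in I$. The function
\[u_h=\Delta_{(h_{i'}+y_{i'})_{i'\in I\setminus\{i\}}}u\]
depends only on the row through $h$ in direction $i$, and $S(h)\subseteq\Spec_{K_1}(\Delta_{h_i+y_i}u_h)$. Let $E_h,E_h'$ be the sets given by Lemma~\ref{lem:lines} for $u_h$ with parameter $K_1$, chosen once for each row. By averaging, there is $r\in G$ which belongs to $E_h'$ for at most a proportion $1/K_1$ of all $h$. Discard every $h$ for which $r\in E_h'$ or $h_i+y_i\in E_h$. Doing this for all pairs $(S,i)$ discards at most a proportion $2dK/K_1=1/(2K)$ of $[p]^d$.

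Since derivatives commute and $r$ does not depend on $h$, each map
\[h\mapsto\Spec_{K_2}(\Delta_{jr}u_h)=\Spec_{K_2}\big(\Delta_{(h_{i'}+y_{i'})_{i'\in I\setminus\{i\}}}(\Delta_{jr}u)\big),\qquad|j|<M,\]
is a $K_2$-spectrum of order $s-1$. There are at most $K_2$ of these as $S,i,j$ vary. Apply the inductive hypothesis to them with parameters $K_2$ and $2ML_1$, which only requires $p\ge L^{K^{O(1)}}$. Discard the exceptional points, and cut the boxes so that their sides have between $L_1$ and $2L_1$ terms.

\smallskip\noindent\textbf{Step 2: Covering by polynomials.}
Let $T(h)=\emptyset$ if $h$ has been discarded, and let $T(h)=\bigcup_{S\in\mathcal S}S(h)$ otherwise. Let $Q$ be one of our boxes; its step satisfies $1\le q<p$. Consider a row of $Q$ in direction $i$ which contains an undiscarded point $h$, and consider $S\in\mathcal S$.

If $i\notin I$, then $S$ is constant on the row, so its graph is covered by $K$ lines. If $i\in I$, then $r\notin E_h'$, and the inductive hypothesis at $h$ gives \eqref{eq:bohr} for $u_h$ and every $\ell\le2L_1$. We may thus apply Lemma~\ref{lem:lines} to the $i$th side of $Q$ translated by $y_i$. It covers the graph of $S$ over the undiscarded points of the row by $M$ lines.

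So $T$ satisfies the hypothesis of Lemma~\ref{lem:interpolate} on $Q$, with parameter $KM$. After discarding at most $|Q|/(KM)$ further points, we have $K^{O(1)}$ polynomials whose values cover $T(h)$ for every remaining $h\in Q$.

\smallskip\noindent\textbf{Step 3: Refining the boxes.}
Lift these polynomials to have integer coefficients, divide them by $p$, and apply Lemma~\ref{lem:partition} to $Q$. This is permitted when $C'$ is large enough. Doing so for every $Q$ gives a partition into boxes of width at least $L$ for which \eqref{eq:annihilate} holds at all undiscarded points. The proportion discarded is at most $1/(2K)+1/K_2+1/(KM)\le1/K$.
\end{proof}

\subsection{Covering the spectrum of a derivative by lines}\label{sub:lines}

\begin{proof}[Proof of Lemma~\ref{lem:lines}]
Write elements of $G^2$ as $a=(a_1,a_2)$. Put $F(t,\xi)=|\widehat{\Delta_tu}(\xi)|^2$ and $\Sigma=\{a\in G^2\colon F(a)\ge1/K\}$. For each $t$ we have $\sum_\xi F(t,\xi)\le1$, so $\Sigma$ has at most $K$ points with any given first coordinate. Fourier inversion gives, for all $t,\rho\in G$,
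\begin{equation}\label{eq:symmetry}
\sum_\xi F(t,\xi)e_p(\rho\xi)=\E_x\Delta_\rho\Delta_tu(x)=\sum_\zeta F(\rho,\zeta)e_p(t\zeta).
\end{equation}
None of the implied constants below depends on $C_0$, which we take to be large.

\smallskip\noindent\textbf{Step 1: Splitting into sets of small doubling.}
For $a\in G^2$ let $u_a(x)=u(x+a_1)e_p(-a_2x)$, so that $|\langle u_a,u_b\rangle|^2=F(a-b)$. Let $\Gamma\subseteq\Sigma$ be nonempty. For $a\in\Gamma$ choose $c_a$ of modulus $1$ with $c_a\langle u_a,u\rangle\ge K^{-1/2}$. By Cauchy--Schwarz,
\[K^{-1}\le\nm{\E_{a\in\Gamma}c_au_a}_{L^2}^2\le\E_{a,b\in\Gamma}F(a-b)^{1/2},\]
and therefore
\begin{equation}\label{eq:energy}
\E_{a,b\in\Gamma}F(a-b)\ge K^{-2}.
\end{equation}
Since $\sum_zF(z)^2\le p$, another application of Cauchy--Schwarz shows that $a-b=a'-b'$ has at least $K^{-4}|\Gamma|^4/p$ solutions in $\Gamma$. This is at least $K^{-5}|\Gamma|^3$ if $|\Gamma|\ge p/K$.

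We may therefore use Fact~\ref{fact:BSG} to remove pieces from $\Sigma$ until fewer than $p/K$ points remain. Let $E$ be the set of first coordinates of the remaining points. For some $J$ with $K\le J\le K^{O(1)}$, there are at most $J$ pieces, and each piece $\Gamma$ satisfies
\[|\Gamma|\ge p/J,\qquad|\Gamma-\Gamma|\le J|\Gamma|.\]
Fix a piece $\Gamma$. For a uniformly random $a\in\Gamma$ we have
\begin{equation}\label{eq:spread}
\mathbb P(a_1=t)\le K/|\Gamma|\le J^2/p\qquad\text{for every }t\in G.
\end{equation}

\smallskip\noindent\textbf{Step 2: A set with small fibres.}
Define
\[\nu(z)=\E_{a\in\Gamma}F(z+a),\qquad X=\{z\in G^2\colon\nu(z)\ge J^{-20}\},\qquad Y=X+\Gamma.\]
Note that $\sum_\xi\nu(t,\xi)\le1$ for every $t$. Choose a maximal set $Z\subseteq X$ for which the translates $z+\Gamma$, $z\in Z$, are disjoint. The sum of $F$ over each of these translates is at least $J^{-21}p$, so $|Z|\le J^{21}$. By maximality, $X\subseteq Z+\Gamma-\Gamma$.

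Let $W$ be either $Y-Y-Y$ or $\Gamma-Y$. Fact~\ref{fact:PR} gives $|W+\Gamma|\le J^{O(1)}p$. By \eqref{eq:spread}, the points of $\Gamma$ have at least $p/J^2$ distinct first coordinates. Translates of a fibre of $W$ by points with distinct first coordinates are disjoint, so
\begin{equation}\label{eq:fibre}
|\{\xi\colon(t,\xi)\in W\}|\le J^{O(1)}\qquad\text{for every }t\in G.
\end{equation}

\smallskip\noindent\textbf{Step 3: Choosing $r$.}
Let $\nu_0=\nu1_{G^2\setminus X}$ and $\lambda(t,\rho)=|\sum_\xi\nu_0(t,\xi)e_p(\rho\xi)|$. Then $\lambda\le1$, and $\E_\rho\lambda(t,\rho)^2=\sum_\xi\nu_0(t,\xi)^2\le J^{-20}$. We ask that $r$ satisfy
\begin{gather}
\E_{i,j\in[M]}\E_{t\in G}\lambda(t,(i-j)r)\le J^{-6},\label{eq:r1}\\
\nm{r\xi/p}>3K/M\qquad\text{whenever }\xi\ne0\text{ and }(0,\xi)\in Y-Y-Y.\label{eq:r2}
\end{gather}
For uniformly random $r$, the left side of \eqref{eq:r1} has mean at most $J^{-10}+1/M$, because $(i-j)r$ is uniform when $i\ne j$. So \eqref{eq:r1} fails with probability at most $J^{-4}+J^6/M$. Each $\xi\ne0$ has $\nm{r\xi/p}\le3K/M$ with probability at most $7K/M$, so by \eqref{eq:fibre} the condition \eqref{eq:r2} fails with probability at most $J^{O(1)}/M$.

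Let $E'$ be the set of $r$ for which one of the two conditions fails for some piece. Then $|E'|/p\le J^{-3}+J^{O(1)}/M\le1/K$. From now on $r\notin E'$, and $q,\ell$ satisfy \eqref{eq:bohr}.

\smallskip\noindent\textbf{Step 4: Bogolyubov's argument.}
Consider the Fej\'er kernel $R(\xi)=\E_{i,j\in[M]}e_p((i-j)r\xi)$. It satisfies $R(0)=1$ and $0\le R(\xi)\le(2M\nm{r\xi/p})^{-2}$. Put
\begin{equation}\label{eq:Phi}
\Phi(t)=\sum_\xi R(\xi)\,\E_{b\in\Gamma}\nu((t,\xi)-b)=\sum_\xi R(\xi)\,\E_{a,b\in\Gamma}F((t,\xi)+a-b).
\end{equation}
Keeping only the term $\xi=0$ and using \eqref{eq:energy}, we see that $\Phi(0)\ge K^{-2}$. Expanding $R$ and applying \eqref{eq:symmetry} gives
\[\Phi(t)=\E_{i,j\in[M]}\sum_\zeta F(\rho,\zeta)\,|\gamma(\rho,\zeta)|^2e_p(t\zeta),\]
where $\rho=(i-j)r$ and $\gamma(\rho,\zeta)=\E_{a\in\Gamma}e_p(a_1\zeta-a_2\rho)$. By Parseval's identity and \eqref{eq:spread},
\[\sum_\zeta|\gamma(\rho,\zeta)|^2\le p\sum_t\mathbb P(a_1=t)^2\le J^2.\]

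Let $t=mq$ with $0\le m\le\ell$. By \eqref{eq:bohr}, for each $\zeta$ either $F(\rho,\zeta)<1/M$ or $\nm{t\zeta/p}\le1/M$. In both cases $F(\rho,\zeta)|e_p(t\zeta)-1|\le2\pi/M$. Hence
\[\Phi(t)\ge\Phi(0)-2\pi J^2/M\ge\tfrac34K^{-2}.\]
If $(t,\xi)\notin Y$, then $(t,\xi)-b\notin X$ for all $b\in\Gamma$. By \eqref{eq:spread} and \eqref{eq:r1}, such $\xi$ contribute to \eqref{eq:Phi} at most
\[\sum_\xi R(\xi)\,\E_{b\in\Gamma}\nu_0((t,\xi)-b)\le\E_{i,j\in[M]}\E_{b\in\Gamma}\lambda(t-b_1,(i-j)r)\le J^{-4}\le\tfrac14K^{-2}.\]
The remaining $\xi$ contribute at least $\frac12K^{-2}$, and the weights multiplying $R(\xi)$ in \eqref{eq:Phi} have sum at most $1$. So one of the remaining $\xi$, which we call $\psi_m$, has $R(\psi_m)\ge\frac12K^{-2}$. Thus
\[(mq,\psi_m)\in Y\quad\text{and}\quad\nm{r\psi_m/p}\le K/M\qquad(0\le m\le\ell).\]

\smallskip\noindent\textbf{Step 5: Finding the lines.}
For $0\le m<\ell$, the element $\theta=\psi_{m+1}-\psi_m-\psi_1$ satisfies $(0,\theta)\in Y-Y-Y$ and $\nm{r\theta/p}\le3K/M$. It is therefore zero, by \eqref{eq:r2}. It follows that $\psi_m=m\psi_1$ for $0\le m\le\ell$.

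Now if $(t_0+mq,\xi)\in\Gamma$ with $0\le m<\ell$, then $(t_0,\xi-m\psi_1)\in\Gamma-Y$. By \eqref{eq:fibre}, the part of $\Gamma$ above $P$ lies on $J^{O(1)}$ lines with direction $(q,\psi_1)$. Taking all pieces together, we cover the part of $\Sigma$ above $P\setminus E$ by $J^{O(1)}\le M$ lines.
\end{proof}

\section{Proof of Theorem \ref{thm:main} given Proposition \ref{prop:model}}\label{sec:increment}

Fix $k\ge3$ and put $c=1/(4k^2)$. The density increment takes the following form.

\begin{proposition}\label{prop:increment}
There is $C=C(k)$ with the following property. Suppose that $A\subseteq[N]$ has density $\delta>0$ and contains no nonconstant $k$-term progression, and that $N\ge L^{(2/\delta)^C}$. Then $A$ has density greater than $(1+c)\delta$ on some progression in $[N]$ with at least $L$ terms.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Proposition~\ref{prop:increment}]
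Let $\delta=r_k(N)/N$, and put
\[B=\lceil(2/\delta)^C\rceil,\qquad m=\lceil\log(2/\delta)/\log(1+c)\rceil.\]
Suppose that $N\ge2^{B^m}$. Starting from an extremal set, apply the proposition with $L=2^{B^{m-1}},2^{B^{m-2}},\ldots,2$ in turn, each time identifying the new progression with an interval. The density only increases, so each application is valid. The final density exceeds $(1+c)^m\delta\ge2$, which is absurd. Therefore
\[\log\log N\le m\log B\ll(\log(2/\delta))^2,\]
and the theorem follows on solving for $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:increment}]
Suppose that there is no such progression. Put $\alpha=\min(1,(1+c)\delta)$ and $K=\lceil64k^2\delta^{-k}\rceil$. If $C$ is large, then $N\ge K$, and Proposition~\ref{prop:model} gives $g\colon[N]\to[0,\alpha]$ with $\nm{1_A-g}_{U^{k-1}[N]}\le1/K$. For $f\colon[N]\to\R$ write
\[\Lambda(f)=N^{-2}\sum_{x,y\in\Z}\prod_{i=0}^{k-1}f(x+iy).\]
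Take a prime $2N<p\le4N$. By \eqref{eq:compare} we have $\nm{1_A-g}_{U^{k-1}(G)}\le1/K$. Fact~\ref{fact:gowers}(b), with the $k$ factors replaced one at a time, now gives
\begin{equation}\label{eq:close}
|\E_{x\in[N]}g(x)-\delta|\le4/K,\qquad|\Lambda(1_A)-\Lambda(g)|\le16k/K.
\end{equation}
In particular, the nonnegative function $1-g/\alpha$ has mean at most $c+4/(K\delta)\le2c$ on $[N]$.

The pairs $(x,y)$ for which $x,\ldots,x+(k-1)y$ all lie in $[N]$ correspond to ordered pairs of endpoints congruent modulo $k-1$. By Cauchy--Schwarz there are at least $N^2/k$ of them. At most $N$ of them have a prescribed $i$th term. Since $\prod_ia_i\ge1-\sum_i(1-a_i)$ for $a_i\in[0,1]$, we obtain
\[\Lambda(g/\alpha)\ge\frac1k-2ck=\frac1{2k}.\]
Hence \eqref{eq:close} gives $\Lambda(1_A)\ge\delta^k/(2k)-16k/K\ge\delta^k/(4k)$. But $A$ contains only constant progressions, so $\Lambda(1_A)=\delta/N\le1/K<\delta^k/(4k)$. This is a contradiction.
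\end{proof}

\appendix

\section{Standard estimates}\label{app:standard}

These are the results that we quote. The first three may be found in \cite[Sections~2.5, 6.5, and 11.1]{TV06}, and the last in \cite[Section~4]{GT12}.

\begin{fact}[Balog--Szemer\'edi--Gowers]\label{fact:BSG}
Let $\Gamma$ be a finite nonempty subset of an abelian group, and suppose that $a-b=a'-b'$ has at least $|\Gamma|^3/K$ solutions in $\Gamma$. Then some $\Gamma'\subseteq\Gamma$ satisfies $|\Gamma'|\ge K^{-O(1)}|\Gamma|$ and $|\Gamma'-\Gamma'|\le K^{O(1)}|\Gamma'|$, with absolute implied constants.
\end{fact}

\begin{fact}[Pl\"unnecke--Ruzsa]\label{fact:PR}
If a finite subset $\Gamma$ of an abelian group has $|\Gamma-\Gamma|\le J|\Gamma|$, then its iterated sumsets satisfy $|m\Gamma-n\Gamma|\le J^{m+n}|\Gamma|$ for all $m,n\ge1$.
\end{fact}

\begin{fact}[Gowers--Cauchy--Schwarz and generalized von Neumann inequalities]\label{fact:gowers}
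\leavevmode
\begin{enumerate}
\item[(a)] If $s\ge1$ and the functions $f_\omega\colon\Z\to\R$ are finitely supported, then
\[\bigg|\sum_{x\in\Z,\,h\in\Z^s}\prod_{\omega\in\{0,1\}^s}f_\omega(x+\omega\cdot h)\bigg|\le\prod_{\omega\in\{0,1\}^s}\nm{f_\omega}_{U^s(\Z)}.\]
\item[(b)] If $p\ge k\ge3$ and $f_0,\ldots,f_{k-1}\colon G\to[-1,1]$, then
\[\bigg|\E_{x,y\in G}\prod_{i=0}^{k-1}f_i(x+iy)\bigg|\le\min_i\nm{f_i}_{U^{k-1}(G)}.\]
In particular, $|\E_{x\in G}f_0(x)|\le\nm{f_0}_{U^{k-1}(G)}$.
\end{enumerate}
\end{fact}

\begin{fact}[Weyl]\label{fact:weyl}
Fix $D\ge1$. If $0<\sigma<1/2$ and $|\E_{n\in[N]}e(\theta n^D)|\ge\sigma$, then there is a positive integer $a\le\sigma^{-O(1)}$ with $\nm{a\theta}\le\sigma^{-O(1)}N^{-D}$.
\end{fact}

\section{A short proof of Schmidt's polynomial recurrence}\label{app:schmidt}

The next result is due to Schmidt \cite{Sch77}. Its dependence on $K$ was made explicit in \cite{GT09} for squares, and the same calculation is carried out for higher powers in \cite{LSS23}. The proof below is a version of Schmidt's descent in which we keep track of approximate linear relations instead of lattices.

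\begin{proposition}\label{prop:schmidt}
Fix $D\ge1$. For every $\alpha\in\R^K$ there is a positive integer $n\le(KL)^{O(K^2)}$ such that $\nm{n^D\alpha_i}\le1/L$ for all $i$.
\end{proposition}

\begin{proof}
Let $R=(KL)^3$, $B=[-R,R]^K\cap\Z^K$, and $\sigma=1/(2|B|)$. Expand
\[\Psi(x)=\prod_{i=1}^K\cos^{2R}(\pi x_i)=\sum_{\xi\in B}c_\xi e(\xi\cdot x).\]
The coefficients are nonnegative and sum to $1$. The largest is $c_0$, so $c_0\ge2\sigma$. If $\nm{x_i}>1/L$ for some $i$, then $\Psi(x)\le(1-4/L^2)^R\le e^{-4K^3L}\le\sigma$.

Put $H=R^{CK}$, with $C$ large in terms of $D$, and put $N_j=H^{K-j}$. Suppose that no $n\le H^K$ has the required property. For $j=0,\ldots,K$ we construct a positive integer $q\le H^j$ and a $j$-dimensional subspace $V\subseteq\mathbb Q^K$, spanned by elements of $B$, such that
\begin{equation}\label{eq:relations}
\nm{q^D\xi\cdot\alpha}\le\tfrac14N_j^{-D}\qquad\text{for all }\xi\in V\cap B.
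\end{equation}
For $j=0$ take $q=1$ and $V=\{0\}$.

Given $q$ and $V$ at stage $j$, our assumption implies that
\[\sum_{\xi\in B}c_\xi\,\E_{n\in[N_j]}e(n^Dq^D\xi\cdot\alpha)=\E_{n\in[N_j]}\Psi((nq)^D\alpha)\le\sigma.\]
By \eqref{eq:relations}, the terms with $\xi\in V$ have nonnegative real part, and the term $\xi=0$ is at least $2\sigma$. So some $\xi_*\in B\setminus V$ satisfies $|\E_{n\in[N_j]}e(n^Dq^D\xi_*\cdot\alpha)|\ge\sigma$. When $j=K$ this is impossible, which will be our contradiction.

If $j<K$, adjoin $\xi_*$ to a basis of $V$ drawn from $B$, obtaining a basis of a larger space $V'$. By Fact~\ref{fact:weyl} and \eqref{eq:relations}, there is a positive integer $a\le R^{O(K)}$ such that $\nm{aq^D\xi\cdot\alpha}\le R^{O(K)}N_j^{-D}$ for each vector $\xi$ of this basis. Let $b\le R^{2K}$ be the absolute value of a nonzero maximal minor of the basis. By Cramer's rule, for each $\xi\in V'\cap B$ the vector $b\xi$ is an integer combination of the basis vectors, with coefficients of size at most $R^{2K}$. Hence
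\[\nm{(abq)^D\xi\cdot\alpha}\le R^{O(K)}N_j^{-D}\qquad\text{for all }\xi\in V'\cap B.\]
For large $C$ the right side is at most $\frac14N_{j+1}^{-D}$, and $ab\le H$. So $abq$ and $V'$ serve at stage $j+1$.
\end{proof}

\section{Deferred lemmas}\label{app:deferred}

We begin with interpolation between random slices, following the idea of \cite[Section~16]{Gow01}.

\begin{proof}[Proof of Lemma~\ref{lem:interpolate}]
We induct on $d$; the case $d=1$ is the hypothesis. For $d>1$ write $h=(h',t)$ with $t\in P_d$, and put $m=4K^2$. For each $t$, apply the inductive hypothesis to $T(\cdot,t)$ with parameter $2Km$. This gives a set $\mathcal F_t$ of $K^{O(1)}$ polynomials in $h'$, and an exceptional set $E_t$ of density at most $1/(2Km)$.

For each $h'$, fix $K$ lines covering the graph of $T(h',\cdot)$. Choose $t_0,\ldots,t_m\in P_d$ independently and uniformly. Given $h'$ and one of its lines, consider the indices $j$ for which the point $(t_j,\xi)$ of that line has $\xi\in T(h',t_j)$. Call such an index \emph{essential} if its point is not in the affine span of the points belonging to the other such indices. Each line has at most two essential indices. By symmetry, the index $0$ is essential for some line with probability at most $2K/(m+1)\le1/(2K)$. We may therefore fix $t_1,\ldots,t_m$ so that this happens for at most a proportion $1/(2K)$ of the points $(h',t_0)\in Q$.

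Discard those points, and also all points with $h'\in E_{t_1}\cup\cdots\cup E_{t_m}$. In total we have discarded at most $|Q|/K$ points. Let $(h',t_0)$ be any other point, and let $\xi\in T(h',t_0)$. Then $(t_0,\xi)$ lies in the affine span of one or two points of the form $(t_j,\xi_j)$, with $j\ge1$ and $\xi_j\in T(h',t_j)$. So $\xi$ equals
\[\phi(h')\qquad\text{or}\qquad\frac{(t_j-t_0)\phi(h')+(t_0-t_i)\phi'(h')}{t_j-t_i}\]
for some $i,j\in[m]$, $\phi\in\mathcal F_{t_i}$, and $\phi'\in\mathcal F_{t_j}$, with $t_i\ne t_j$ in the second case. These expressions give $K^{O(1)}$ polynomials in $(h',t_0)$, each of degree at most $d$.
\end{proof}

The last proof is the usual removal of leading coefficients, as in \cite{Gow01,GT09,LSS24a}. We use recurrence for a power one higher than the degree, to allow for the factor $q(h)$.

\begin{proof}[Proof of Lemma~\ref{lem:partition}]
We induct on $D$. When $D=0$ the polynomials vanish. Let $D\ge1$, let $C'$ be the constant for $D-1$, and put $L_1=(2L)^{K^{C'}}$. Let $q$ be the step of the given box. Between them, the polynomials have at most $Kd^{D-1}$ coefficients $\alpha$ of monomials of degree $D-1$. Proposition~\ref{prop:schmidt} gives a positive integer $n\le L^{K^{O(1)}}$ such that all these coefficients satisfy
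\[\nm{(nq)^D\alpha}\le(2L)^{-1}(2dL_1)^{-D}.\]
If $C$ is large, we can cut the box into boxes $Q'$ of step $nq$ whose sides have between $L_1$ and $2L_1$ terms.

On one such box write $h=h^0+nqm$, where the coordinates of $m$ are integers in $[0,2L_1)$. In multi-index notation,
\[\phi_i(h)=\phi_i'(h)+\sum_{|\mu|=D-1}(nq)^{D-1}\alpha_{i,\mu}m^\mu,\]
where the $\alpha_{i,\mu}$ are the coefficients above and $\phi_i'$ is a real polynomial of degree less than $D-1$. Partition $Q'$ by applying the inductive hypothesis to the $\phi_i'$, with $2L$ in place of $L$. Each resulting box lies in $Q'$ and has width at least $2$, so its step is $n'nq$ for some integer $n'\le2L_1$. Therefore
\[\nm{q(h)\phi_i(h)}\le\frac1{2L}+2L_1\cdot(2dL_1)^{D-1}\cdot(2L)^{-1}(2dL_1)^{-D}\le\frac1L.\qedhere\]
\end{proof}

\end{document}
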